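\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pr}{\mathrm{pr}}
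\newcommand{\prim}{\mathrm{prim}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Linear relations among $d$-elliptic loci in $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology classes of the $d$-elliptic loci in the moduli space of smooth curves of genus $g$ satisfy exactly the same linear relations as the Fourier coefficients of the modular forms of weight $2g$ divisible by $\Delta^2$. They therefore span a space of non-tautological classes of dimension about $g/6$. The proof degenerates to curves of geometric genus three, and from there to Noether--Lefschetz cycles with coefficients on the moduli space of abelian surfaces.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper determines every linear relation among the classes of the \emph{$d$-elliptic loci} in the cohomology of $\M_g$. The survey \cite{Lar26} covers tautological rings, \cite{GL24} covers Noether--Lefschetz cycles, and \cite{Zag08} covers modular and quasimodular forms.

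Let $g\ge2$. Write $\NL_{g,d}$ for the stack of homomorphisms $h:F\to A$ from an elliptic curve to a principally polarized abelian variety of dimension $g$ with $\deg h^*\Theta=d$. It is smooth, and it is finite and unramified over $\A_g$ with image of codimension $g-1$. Pull its class back by the Torelli map:
\[Z_{g,d}:=\Tor^*[\NL_{g,d}]\quad\in H^{2g-2}(\M_g).\]
For $d\ge2$, let $\HH_{g,d}\subseteq\M_g$ be the locus of curves with a degree $d$ map to a genus one curve that is \emph{primitive}, meaning surjective on $H_1(-,\ZZ)$. It is irreducible \cite{GK87} of codimension $g-1$. A homomorphism $F\to J(C)$ of degree $d$ is the same as a map $C\to F$ of degree $d$ up to translation, so
\begin{equation}\label{e:triangular}
Z_{g,d}=\sum_{e\mid d,\ e>1}\mu_{d,e}\,[\HH_{g,e}],\qquad \mu_{d,e}>0.
\end{equation}

Write $M_k\supseteq S_k$ for the modular and cusp forms of weight $k$ for $\SL_2(\ZZ)$, write $a_d(f)$ for the coefficient of $q^d$ in $f$, and let $\Delta=\sum\tau(n)q^n\in S_{12}$ be the discriminant.

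\begin{theorem}[$=$\ref{thm:main}]\label{t:0.1}
Let $c_1,c_2,\dots$ be rational numbers, almost all zero. Then
\[\sum_d c_dZ_{g,d}=0\quad\in H^{2g-2}(\M_g)\]
if and only if $\sum_d c_d\,a_d(f)=0$ for every $f\in\Delta^2M_{2g-24}$.
\end{theorem}

Put $s:=\dim S_{2g}$. This is $\lfloor g/6\rfloor-1$ if $g\equiv1\pmod 6$, and $\lfloor g/6\rfloor$ otherwise.

\begin{corollary}\label{cor:basis}
The classes $[\HH_{g,2}],\dots,[\HH_{g,s}]$ are a basis for the span of all the $[\HH_{g,d}]$ in $H^{2g-2}(\M_g)$.
\end{corollary}

The tautological ring of $\M_g$ vanishes in codimension $g-1$ \cite{Loo95}, so every nonzero class in this span is non-tautological.

\begin{corollary}\label{cor:nontaut}
The Chow group $\mathrm{CH}^{g-1}(\M_g)_\QQ$ has dimension at least $s-1$. The class of $\HH_{g,d}$ is non-tautological, in Chow and in cohomology, if $g=6d$ or $g\ge 6d+2$.
\end{corollary}

\medskip

T.~Graber and R.~Pandharipande found the first non-tautological algebraic classes by restricting bielliptic loci to a product of moduli spaces and exhibiting an odd K\"unneth component \cite{GP03}. With this method J.~van Zelm showed that $[\HH_{12,2}]$ is non-tautological \cite{vZ18}. Arena et al.\ did the same for $[\HH_{g,2}]$ with $g\ge16$ even \cite[Theorem B]{ACC+24}. C.~Lian treated covers of higher degree on $\Mb_{g,n}$, subject to the nonvanishing of a Fourier coefficient \cite{Lia21}. F.~Greer and Lian conjectured that the classes $[\NL_{g,d}]$ are the coefficients of a modular form of weight $2g$ \cite{GL24}. In cohomology this was recently proved by L.~Garc\'ia, Greer and A.~Iribar L\'opez \cite{GGI26} and by H.~Yao \cite{Yao26}. The ``if'' direction of Theorem~\ref{t:0.1} follows from their work. Our contribution is the converse, whose proof does not use modularity.

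To our knowledge, the converse was known only for $g\le13$, where $\Delta^2M_{2g-24}$ is zero or spanned by $\Delta^2$. The detection of bielliptic classes in \cite{vZ18,ACC+24} needs a cusp form of weight $g$, so it does not apply in odd genus or in genus $14$. The case $d=2$ of Corollary~\ref{cor:nontaut} includes $g=14$ and $15$, two of the five genera in which \cite{ACC+24} left the existence of non-tautological classes undecided.

The first ingredient of the proof is an independence theorem on $\A_2$. Let $W$ be the symplectic local system of highest weight $(g-3,g-13)$. In Section~\ref{s:1} we push the cohomology class of $\Delta$ forward from $\NL_{2,n}$ to obtain classes $N_n\in H^3(\A_2,W)$. These are special cycles with coefficients in the manner of J.~Funke and J.~Millson \cite{FM06}.

\begin{theorem}[$=$\ref{thm:genustwo}]
Let $g\ge14$. If $\sum_n c_nN_n=0$, then $\sum_n c_na_n(f)=0$ for every $f\in S_{2g-12}$.
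\end{theorem}

D.~Petersen and O.~Tommasi introduced the Gysin map from the product locus in $\A_2$ as a tool for finding non-tautological classes \cite{PT14}. They showed that it is nonzero in highest weight $(11,1)$ \cite{PT24}, which corresponds to $N_1$ for $g=14$. Our argument has the classical shape of a nonvanishing proof for a theta lift: a Hecke relation, one intersection series, and Rankin's method. As in \cite{HZ76}, the series needs a correction from the cusp.

The second ingredient carries a relation on $\M_g$ down to $\A_2$. We restrict it to curves of geometric genus three with $g-3$ nodes and integrate over the positions of the nodes. The difficulty is that classes supported on the boundary of $\Mb_g$ need not integrate to zero. They leave cup products of classes of lower degree on $\M_3^{\ct}$, in groups that we cannot compute. Section~\ref{s:3} disposes of these by a parity argument. Section~\ref{s:4} assembles the proof, and Section~\ref{s:5} gives examples.

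\subsection{Conventions and Definitions}

We work with Deligne--Mumford stacks over $\CC$. Cohomology has complex coefficients. For a proper map of smooth stacks we use the Gysin pushforward with local coefficients, with its projection and excess intersection formulas. Unless stated otherwise, $g\ge14$ and
\[m:=g-3,\qquad b:=g-13=m-10,\qquad k:=2g-12=2b+14.\]

Write $V$ for the standard representation of $\Sp_{2r}$ and for the local system $H_1(A,\CC)$ on $\A_r$, with symplectic form $\ip{\ ,\ }$. Every algebraic representation of $\Sp_{2r}$ gives a local system on any stack over $\A_r$, denoted by the same letter. It has \emph{parity} $\epsilon$ if $-1$ acts by $(-1)^\epsilon$. The adjoint of a homomorphism $h$ of principally polarized abelian varieties is $h^\dagger$.

These local systems are polarizable variations of Hodge structure; we ignore Tate twists. If $L$ has weight $w$ on a smooth stack $X$, then $H^i(X,L)$ has weights at least $i+w$. We call its classes of weight $i+w$ \emph{pure}. Pullbacks, cup products and proper pushforwards between smooth stacks preserve purity. We use the following consequence of the weight spectral sequence (\cite[Corollaire 8.2.8]{Del74} for proper $X$ and constant $L$, and \cite{Sai90} in general):
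\begin{equation}\label{e:pure}
\parbox{0.8\textwidth}{A pure class that vanishes on the complement of a normal crossings divisor is pushed forward from the normalization of that divisor.}
\end{equation}

Let $U$ be the local system on $\A_1$ of homogeneous polynomials of degree $10$ on $V$. Let $0\ne\delta\in H^1(\A_1,U)$ be the Eichler--Shimura class of $\Delta$, and fix a lift $\delta_c\in H^1_c(\A_1,U)$. An elliptic curve $F$ is the source of $\sigma(j):=\sum_{i\mid j}i$ isogenies of degree $j$. The class $\delta$ is a Hecke eigenvector:
\begin{equation}\label{e:hecke}
\sum_{\psi:F\to F',\ \deg\psi=j}\delta_{F'}\circ\psi=\tau(j)\,\delta_F .
\end{equation}
Here and below, a sum over isogenies means the trace along the finite \'etale cover that parametrizes them.

\section{Noether--Lefschetz Cycles with Coefficients}\label{s:1}

We define the cycles on $\A_3$ and $\A_2$ and compute their behavior under restriction and under Hecke correspondences.

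\begin{definition}
Let $\OO=\bigoplus\OO^{i,j}$ be the ring of polynomial functions on the cone
\[\{(x,y)\in V\times V:\ip{x,y}=0\},\]
graded by the degrees in $x$ and $y$. When $\dim V=4$, let $W\subseteq\OO^{b,m}$ be the subspace of functions invariant under $(x,y)\mapsto(x+ty,y)$ for all $t\in\CC$. By the Borel--Weil theorem, $W$ is the irreducible representation of $\Sp_4$ of highest weight $(m,b)$.
\end{definition}

\begin{definition}
On $\NL_{3,d}$, the function $\ip{h^\dagger x,h^\dagger y}^m$ is a flat section of $\OO^{m,m}$. Call its pushforward
\[\alpha_d\in H^4(\A_3,\OO^{m,m}).\]
On $\NL_{2,n}$ there is a map of local systems
\[s_h:U_F\to W,\qquad s_h(\varphi)(x,y):=\varphi(h^\dagger y)\,\ip{h^\dagger x,h^\dagger y}^b.\]
Call the pushforward of $s_h(\delta_F)$
\[N_n\in H^3(\A_2,W)\subseteq H^3(\A_2,\OO^{b,m}).\]
\end{definition}

\begin{remark}\label{rmk:primitive}
Let $\alpha_d^{\prim}$ be the contribution to $\alpha_d$ of the open and closed substack where $h$ is injective. Every $h$ is uniquely an isogeny followed by an embedding, and an isogeny of degree $j$ multiplies the section by $j^m$. Therefore
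\[\alpha_d=\sum_{e\mid d}\sigma(d/e)\,(d/e)^m\,\alpha_e^{\prim}.\]
\end{remark}

\begin{construction}\label{const:rho}
On $\A_1\times\A_2$, write $x=(x_1,x')$ and $y=(y_1,y')$. Setting $y_1=0$ and taking the part of degree $10$ in $x_1$ gives a map of local systems
\[\mathrm{res}:\OO^{m,m}\to U\boxtimes\OO^{b,m}.\]
Normalize the invariant pairing on $U$ so that $\varphi$ and $\ip{-,w}^{10}$ pair to $\varphi(w)$. Use it to define
\[\varrho:H^4(\A_3,\OO^{m,m})\to H^3(\A_2,\OO^{b,m}),\qquad
\varrho(\alpha):=\pr_{2*}\big(\delta_c\cup\mathrm{res}(\alpha|_{\A_1\times\A_2})\big).\]
The class $\varrho(\alpha)$ depends only on the K\"unneth component of $\alpha|_{\A_1\times\A_2}$ that has degree one on $\A_1$.
\end{construction}

\begin{lemma}\label{lem:restriction}
For every $d\ge1$,
\[\varrho(\alpha_d)=\binom{m}{10}\sum_{j+n=d,\ j,n\ge1}\tau(j)\,N_n.\]
\end{lemma}

\begin{proof}
The pullback of $\NL_{3,d}$ to $\A_1\times\A_2$ is the stack of pairs $h_1:F\to E$, $h':F\to A'$ of degrees $j,n$ with $j+n=d$. The map $\mathrm{res}$ sends the section to
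\[\binom m{10}\ip{x_1,h_1h'^\dagger y'}^{10}\,\ip{h'^\dagger x',h'^\dagger y'}^b.\]
This vanishes if $j=0$ or $n=0$, so those components contribute nothing. If $j,n\ge1$, the component is finite \'etale over $\NL_{2,n}$. It is thus smooth of the expected dimension two, and there is no excess. Pairing the displayed section with $\delta_E$ gives $\binom m{10}s_{h'}(\delta_E\circ h_1)$. Sum over $h_1$ using \eqref{e:hecke}.
\end{proof}

A \emph{relation} is a finitely supported sequence $c=(c_n)_{n\ge1}$ with $\sum c_nN_n=0$. We view it as the functional $\sum c_na_n$ on $q$-series. For a prime $p$, let $T_p$ be the Hecke operator of weight $k$ on $q$-series, so that $a_n\circ T_p=a_{pn}+p^{k-1}a_{n/p}$. Terms indexed by $n/p$ are zero unless $p\mid n$.

\begin{lemma}[``Eichler relation'']\label{lem:eichler}
If $c$ is a relation, so is $c\circ T_p$.
\end{lemma}

\begin{proof}
The stack of isogenies $\psi:A'\to A$ of principally polarized abelian surfaces with $\psi^\dagger\psi=p$ is finite \'etale over $\A_2$ in both ways. Together with the map $w\mapsto w(\psi^\dagger x,\psi^\dagger y)$ from $W_{A'}$ to $W_A$, it defines an endomorphism $\mathbf T$ of $H^3(\A_2,W)$. The coefficient map takes $s_{h'}$ to $s_{\psi h'}$. So $\mathbf TN_n$ is the pushforward of $s_h(\delta_F)$ from $\NL_{2,pn}$, with each $h$ weighted by its number of factorizations $h=\psi h'$.

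Factorizations correspond to Lagrangian subspaces of $H_1(A,\ZZ/p)$ containing the image of $H_1(F,\ZZ/p)$. This image is isotropic because $p$ divides $\deg h$. If its rank is $2$, $1$ or $0$, the number of Lagrangians is $1$, $p+1$ or $(p+1)(p^2+1)$. In each case the number equals
\[1+p\cdot\#\{\text{subgroups of order $p$ in }\ker h\}+p^3\cdot\mathbf 1_{F[p]\subseteq\ker h}.\]

The first term gives $N_{pn}$. The second counts factorizations $h=h_1\phi$ with $\phi$ an isogeny of elliptic curves of degree $p$. For these, $s_h(\varphi)=p^bs_{h_1}(\varphi\circ\phi^\dagger)$, and \eqref{e:hecke} applies. The third counts $h=ph_0$, for which $s_h=p^{2b+10}s_{h_0}$. Altogether,
\[\big(\mathbf T-p^{b+1}\tau(p)\big)N_n=N_{pn}+p^{k-1}N_{n/p}.\]
Multiply by $c_n$ and sum.
\end{proof}

\section{Relations in Dimension Two}\label{s:2}

\begin{theorem}\label{thm:genustwo}
If $\sum c_nN_n=0$ in $H^3(\A_2,W)$, then $\sum c_na_n(f)=0$ for every $f\in S_k$.
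\end{theorem}

By Lemma~\ref{lem:eichler}, it suffices to find one $q$-series that is killed by every relation and whose Hecke translates span a space containing $S_k$. We obtain it by intersecting with the product locus.

Write $V=V_1\oplus V_2$ with $V_1=V_2=\CC^2$, so that $\SL_2\times\SL_2\subseteq\Sp_4$. For $t_1,t_2\in\CC$, define $s_{t_1,t_2}:U\to W$ by
\[s_{t_1,t_2}(\varphi):=\varphi(t_1y_1+t_2y_2)\,\ip{t_1x_1+t_2x_2,\ t_1y_1+t_2y_2}^b.\]
These maps are injective for $(t_1,t_2)\ne0$, because $\OO$ is a domain. Give $W$ a Hermitian inner product invariant under the compact group $\Sp_4\cap\mathrm U(4)$. Let
\[\ell:W\to U\]
be the orthogonal projection onto $s_{1,0}(U)$ followed by $s_{1,0}^{-1}$. It is equivariant for the first $\SL_2$ and invariant under the second.

\begin{lemma}\label{lem:polynomial}
There is a homogeneous polynomial $\Pi$ of degree $b$ with
\[\ell\circ s_{t_1,t_2}=t_1^{10}\,\Pi(t_1^2,t_2^2)\cdot\mathrm{id}_U,\qquad \Pi(1,0)=1,\qquad\Pi(1,-1)\ne0.\]
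\end{lemma}

\begin{proof}
The composite commutes with the diagonal $\SL_2$, so it is a scalar. This scalar is a homogeneous polynomial of degree $2b+10$ in $t_1,t_2$. It is even in $t_2$, since $-1$ lies in the second $\SL_2$. The coefficient of $t_1^j$ in $s_{t_1,t_2}(\varphi)$ has degree $j$ in $(x_1,y_1)$. For $j<10$, the representation of the first $\SL_2$ on such functions does not contain $U$, so $\ell$ kills it. This gives $\Pi$, and $\Pi(1,0)=1$ by the definition of $\ell$.

The real rotations of $(t_1,t_2)$ are induced by a circle in $\Sp_4\cap\mathrm U(4)$. Decompose $s_{1,0}(\varphi)$ into weight vectors for this circle, using
\[(1,0)=\tfrac12(1,\sqrt{-1})+\tfrac12(1,-\sqrt{-1}).\]
One of the two extreme components is $2^{-2b-10}s_{1,\sqrt{-1}}(\varphi)$. Distinct weight spaces are orthogonal, so $s_{1,\sqrt{-1}}(\varphi)$ has nonzero inner product with $s_{1,0}(\varphi)$ when $\varphi\ne0$. Hence $\Pi(1,-1)\ne0$.
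\end{proof}

\begin{construction}\label{const:boundary}
Choose integral bases $v_i,w_i$ of $V_i$ with $\ip{v_i,w_i}=1$. Identify $\mathfrak{sp}_4$ with $\mathrm{Sym}^2V$ by $(vv')(x)=\ip{v,x}v'+\ip{v',x}v$, and put
\[R=\tfrac12v_2^2,\qquad P=v_1v_2,\qquad Q=w_1v_2,\qquad P'=v_1w_2,\qquad Q'=w_1w_2.\]
Then
\begin{equation}\label{e:brackets}
[P,Q]=2R,\quad [R,P']=P,\quad[R,Q']=Q,\quad [Q,P']-[P,Q']=-2v_2w_2.
\end{equation}
The stabilizer of $v_2$ is $\SL_2\ltimes\mathsf N$, where $\mathsf N$ is the Heisenberg group with Lie algebra $\fn=\mathrm{span}(P,Q,R)$. Write $W^R$ and $W_R$ for the kernel and cokernel of $R$ on $W$. As $R$ lies in the second $\mathfrak{sl}_2$, the map $\ell$ factors through $W_R$.

Grade $W$ by the weights of the second $\SL_2$. Then $\fn$ raises weights, $W^R$ has nonnegative weights, and $\ell$ kills all nonzero weights. Therefore
\begin{equation}\label{e:invariance}
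\ell(\mathsf n w)=\ell(w)\qquad\text{for }\mathsf n\in\mathsf N,\ w\in W^R.
\end{equation}

Let $\jmath:\A_2\to\Ab_2$ be the partial compactification by degenerations of torus rank one \cite{FC90}. It is smooth, with smooth boundary divisor $\mathcal D$. Use coordinates $(\tau_1,z,\tau_2)$ on Siegel space. The quotient by $(\SL_2\ltimes\mathsf N)(\ZZ)$ is a punctured disc bundle over the universal elliptic curve $\pi:\E\to\A_1$, with fiber coordinate $\exp(2\pi\sqrt{-1}\,\tau_2)$. Filling in $\E$ gives an \'etale chart of $\Ab_2$ along $\mathcal D$.

The product map extends to
\[\iota:\A_1\times\Mb_{1,1}\to\Ab_2.\]
In the chart it is the locus $z=0$, which meets $\E$ transversally along the zero section $o$. Its normal bundle is the tensor product of the two dual Hodge bundles, of degree $-1/24$ on $\Mb_{1,1}$.

The sheaves $\jmath_*W$ and $R^1\jmath_*W$ restrict on $\E$ to the local systems $W^R$ and $W_R$. The map $\ell$ gives morphisms of sheaves $\iota^*\jmath_*W\to\pr_1^*U$ and, by \eqref{e:invariance}, $W^R\to\pi^*U$. Define
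\[I,\ I_\infty:H^3(\Ab_2,\jmath_*W)\to H^1(\A_1,U)\]
by $I(\zeta):=\pr_{1*}\ell(\iota^*\zeta)$ and $I_\infty(\zeta):=\pi_*\ell(\zeta|_\E)$.
\end{construction}

\begin{lemma}\label{lem:cusp}
There is a constant $\kappa$ such that $I(\zeta)=\kappa\,I_\infty(\zeta)$ whenever $\zeta$ restricts to zero on $\A_2$.
\end{lemma}

\begin{proof}
Consider the triangle
\begin{equation}\label{e:triangle}
\jmath_*W\to R\jmath_*W\to R^1\jmath_*W[-1]\to,
\end{equation}
with connecting map $\partial$. Our class is $\zeta=\partial\lambda$ for some $\lambda\in H^1(\mathcal D,W_R)$. Pull back \eqref{e:triangle} by $\iota$ and apply $\ell$. This maps it to the same triangle for $\pr_1^*U$, whose connecting map is the Gysin map of $\A_1\times\{\infty\}$. Hence
\[I(\partial\lambda)=\pm\tfrac12\,\ell(o^*\lambda).\]
The lemma therefore follows from the next claim. The signs are independent of $\lambda$.

\smallskip
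\textbf{Claim:} $I_\infty(\partial\lambda)=\pm(b+1)(b+12)\,\ell(o^*\lambda)$.
\smallskip

Put $\fa=\fn/\CC R$. Restrict \eqref{e:triangle} to $\E$ and apply $R\pi_*$. By the theorem of Nomizu and van Est \cite{Nom54,vE58}, the cohomology of a nilmanifold with unipotent coefficients is computed by invariant forms. The three terms thus become the Chevalley--Eilenberg complexes
\[C^\bullet(\fa,W^R),\qquad C^\bullet(\fn,W),\qquad C^\bullet(\fa,W_R)[-1].\]
These are complexes of algebraic representations of $\SL_2$. The maps between them, and the maps inducing $\ell$, $\pi_*$ and $o^*$, are equivariant. So both sides of the claim are induced by morphisms $C^\bullet(\fa,W_R)\to U$ in the derived category of algebraic representations of $\SL_2$. Those representations are semisimple, so it is enough to compare the two morphisms on $H^0(\fa,W_R)$.

An element of $H^0(\fa,W_R)$ is represented by $w\in W$ with $Pw=Rw'$ and $Qw=Rw''$ for some $w',w''\in W$. Lift it to the cochain $\theta\in C^1(\fn,W)$ with $\theta(R)=w$, $\theta(P)=w'$ and $\theta(Q)=w''$. Then $d\theta$ lies in $C^2(\fa,W^R)$ and represents the image under $\partial$. Integration over the fiber evaluates it on $(P,Q)$, giving $Pw''-Qw'-2w$. Since $\ell\circ R=0$, the relations \eqref{e:brackets} give
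\[\ell(Pw'')=-\ell(P'Rw'')=-\ell(P'Qw),\qquad \ell(Qw')=-\ell(Q'Pw).\]
Thus
\begin{equation}\label{e:dtheta}
\ell\big(d\theta(P,Q)\big)=-\ell\big((P'Q-Q'P+2)w\big).
\end{equation}

Normalize the Casimir element $\Omega$ of $\mathfrak{sp}_4$ to act on highest weight $(m,b)$ by $m(m+4)+b(b+2)$. Normalize the Casimir elements $\Omega_1,\Omega_2$ of the two copies of $\mathfrak{sl}_2$ to act on $\mathrm{Sym}^j$ by $j(j+2)$. Then
\begin{align*}
\Omega-\Omega_1-\Omega_2&=(P'Q+QP')-(Q'P+PQ')\\
&=2(P'Q-Q'P)-2v_2w_2.
\end{align*}
The first equality holds up to a scalar by invariance under $\SL_2\times\SL_2$, and both of its sides act on $v_2\in V$ by $2$. The second is \eqref{e:brackets}. Now $\ell\Omega_1=120\,\ell$, while $\ell$ kills the images of $\Omega_2$ and of $v_2w_2$. With $m=b+10$ we get
\[\ell\circ(P'Q-Q'P)=(b^2+13b+10)\,\ell .\]
So \eqref{e:dtheta} equals $-(b+1)(b+12)\,\ell(w)$, as claimed.
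\end{proof}

Put $\sigma(0):=-1/24$ and $D:=q\frac d{dq}$, and define
\[G:=\sum_{j\ge1,\ i\ge0}\tau(j)\,\sigma(i)\,\Pi(j,i)\,q^{i+j}.\]

\begin{lemma}\label{lem:intersection}
The class $N_n$ extends to a class $\overline N_n\in H^3(\Ab_2,\jmath_*W)$ with
\[I(\overline N_n)=a_n(G)\,\delta,\qquad I_\infty(\overline N_n)=a_n(D^{b+1}\Delta)\,\delta.\]
\end{lemma}

\begin{proof}
Let $F$ range over a compact subset of $\A_1$, so that $H_1(F,\ZZ)$ has a basis of bounded Hodge norm. A homomorphism $h$ of degree $n$ multiplies Hodge norms by $\sqrt n$. The norm of $v_2$ tends to zero along $\E$, so lattice vectors outside $v_2^\perp$ have large norm there. Near $\E$, the image of $h$ on homology therefore lies in $v_2^\perp=V_1\oplus\CC v_2$.

Write such an $h$ as $(h_1,\chi)$, with $h_1:\ZZ^2\to\ZZ^2$ of determinant $n$ and $\chi\in\mathrm{Hom}(\ZZ^2,\ZZ)$. Then $h=\mathsf n\circ(h_1,0)$ for some $\mathsf n\in\mathsf N(\QQ)$. The corresponding branch of $\NL_{2,n}$ is the translate of $\{z=0\}$ by $\mathsf n$. Its closure is smooth and meets $\E$ transversally in a torsion section. The group $\mathsf N(\ZZ)$ changes $\chi$ by the elements of $\mathrm{Hom}(\ZZ^2,\ZZ)\circ h_1$. So each isogeny $h_1:F\to E_1$ accounts for $n$ points of the fiber of $\E$ over $E_1$.

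Adding these boundary points to $\NL_{2,n}$ gives a smooth stack $\overline{\NL}_{2,n}$. It is unramified over $\Ab_2$, transversal to $\mathcal D$, and proper over $\A_1\times\Ab_2$. The map $s_h$ extends to a map from $U_F$ to the pullback of $\jmath_*W$. Cup product with the Thom class defines a Gysin map for any sheaf of coefficients, and $s_h(\delta_c)$ has support proper over $\Ab_2$. Let $\overline N_n$ be its pushforward.

By \eqref{e:invariance}, at each of the $n$ boundary points above we have
\[\ell s_h(\varphi)=\ell s_{(h_1,0)}(\varphi)=n^b\,\varphi\circ h_1^\dagger.\]
Summing over $h_1$ by \eqref{e:hecke} gives $I_\infty(\overline N_n)=n^{b+1}\tau(n)\delta$.

The pullback of $\NL_{2,n}$ to $\A_1\times\A_1$ is the stack of pairs $h_1:F\to E_1$, $h_2:F\to E_2$ of degrees $j,i$ with $j+i=n$. In suitable complex symplectic bases, $h_1^\dagger$ and $h_2^\dagger$ are the scalars $\sqrt j$ and $\sqrt i$. Lemma~\ref{lem:polynomial} gives
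\[\ell s_h(\varphi)=\Pi(j,i)\,\varphi\circ h_1^\dagger.\]
Only the component with $i=0$ acquires points over $\A_1\times\{\infty\}$, since $E_2$ is otherwise isogenous to $F$.

\textbf{Case $j=0$:} The contribution to $I(\overline N_n)$ is zero, since $\ell s_h=0$.

\textbf{Case $j,i\ge1$:} The component is finite \'etale over $\A_1$, so it is smooth of the expected dimension one. For each $h_1$ there are $\sigma(i)$ choices of $h_2$. The contribution is $\tau(j)\sigma(i)\Pi(j,i)\delta$.

\textbf{Case $i=0$:} The component is the product of the stack of isogenies $h_1$ with $\Mb_{1,1}$. Its excess bundle is the normal bundle of $\iota$. The contribution is $-\frac1{24}\tau(n)\Pi(n,0)\delta$.

These add up to $a_n(G)\delta$.
\end{proof}

\begin{lemma}\label{lem:rankin}
For any $\kappa\in\CC$, the smallest space of $q$-series that contains $G-\kappa D^{b+1}\Delta$ and is stable under every $T_p$ contains $S_k$.
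\end{lemma}

\begin{proof}
Let $G_2=\sum_{i\ge0}\sigma(i)q^i$ be the Eisenstein series of weight two. The space of quasimodular forms of weight $k$ is
\[QM_k=\bigoplus_{0\le r<k/2}D^rM_{k-2r}\ \oplus\ \CC\, D^{k/2-1}G_2\]
by \cite[\S5.3]{Zag08}. It has a basis of simultaneous eigenvectors for the $T_p$ with $a_1=1$, which includes the normalized eigenforms $f\in S_k$. Distinct members have distinct systems of eigenvalues, because the eigenvalues determine every $a_n$ with $n\ge1$. So it suffices to show that $G-\kappa D^{b+1}\Delta$ lies in $QM_k$ and has a nonzero component along each such $f$.

Write $\Pi(j,i)=\sum_r\pi_rj^{b-r}i^r$. Then $G=\sum_r\pi_r\,D^{b-r}\Delta\cdot D^rG_2$ lies in $QM_k$, and the Leibniz rule gives
\[G-\kappa D^{b+1}\Delta\equiv\Pi(-1,1)\,\Delta\cdot D^bG_2\pmod{D\,QM_{k-2}}.\]
The constant $\Pi(-1,1)=(-1)^b\Pi(1,-1)$ is nonzero by Lemma~\ref{lem:polynomial}.

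Pass from quasimodular to nearly holomorphic forms. This replaces $G_2$ by its modular completion $G_2^*$, and $D$ by the Maass raising operator $\vartheta$. The image of $\vartheta$ is orthogonal to holomorphic cusp forms. We must therefore show that the Petersson product of $f$ with $\Delta\cdot\vartheta^bG_2^*$ is nonzero.

By Rankin's method, in the form of \cite[Theorem 2]{Shi76}, this product is a nonzero multiple of the value at $t=k-1-b=b+13$ of the meromorphic continuation of
\[\sum_{n\ge1}a_n(f)\,\tau(n)\,n^{-t}.\]
That value is $L(1,f\times\Delta)/\zeta(2)$, where the Rankin--Selberg $L$-function is normalized to have center $1/2$. Rankin--Selberg $L$-functions of cusp forms have no zeros of real part $1$ \cite[Theorem 5.2]{Sha81}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genustwo}]
If $c$ is a relation, then $\sum c_n\overline N_n$ restricts to zero on $\A_2$. By Lemmas~\ref{lem:cusp} and~\ref{lem:intersection}, $c$ kills $G-\kappa D^{b+1}\Delta$. The constant $\kappa$ does not depend on $c$. By Lemma~\ref{lem:eichler}, $c$ then kills every Hecke translate of this series. Apply Lemma~\ref{lem:rankin}.
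\end{proof}

\section{Negligible Classes in Genus Three}\label{s:3}

Write $B:=\M_3^{\ct}$ for the moduli stack of curves of compact type. Let $\C_2:=\M_{2,1}^{\ct}$ be the universal curve over $\M_2^{\ct}\simeq\A_2$. The complement of $\M_3$ in $B$ is a normal crossings divisor. Its normalization is the gluing map
\[\eta:\A_1\times\C_2\to B.\]

\begin{definition}\label{def:negligible}
A class in $H^i(-,L)$ is \emph{even} if it is pure and $L$ has parity $i$. A class in $H^4(B,\OO^{m,m})$ is \emph{negligible} if it is a linear combination of classes of the following two kinds:
\begin{enumerate}
\item images of cup products $\gamma\cup\gamma'$ under equivariant maps $L\otimes L'\to\OO^{m,m}$, where $\gamma\in H^*(B,L)$ and $\gamma'\in H^*(B,L')$ are even of positive degree;
\item pushforwards $\eta_*\beta$.
\end{enumerate}
By \eqref{e:pure}, a pure class that vanishes on $\M_3$ is negligible.
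\end{definition}

\begin{lemma}\label{lem:parity}
If $i\le2$ and $L$ is a representation of $\Sp_4$ of parity $i+1$, then $H^i(\C_2,L)=0$.
\end{lemma}

\begin{proof}
The Leray spectral sequence of $\pi:\C_2\to\A_2$ has terms
\[H^r(\A_2,R^{i-r}\pi_*\CC\otimes L)\]
in total degree $i$. The hyperelliptic involution acts on the coefficient sheaf by $(-1)^{i-r}(-1)^{i+1}=(-1)^{r+1}$. So the terms with $r$ even vanish. If $r=1$, then $i-r\le1$ and the coefficient sheaf comes from an algebraic representation. All of these have $H^1(\A_2,-)=0$. For the trivial representation this holds because $\Sp_4(\ZZ)$ has finite abelianization; for the others see \cite[Theorem 2.1]{Pet15}.
\end{proof}

\begin{proposition}\label{prop:negligible}
If $\alpha\in H^4(\A_3,\OO^{m,m})$ has negligible pullback to $B$, then $\varrho(\alpha)=0$.
\end{proposition}

\begin{proof}
Our local systems split on a product $\A_1\times X$ into summands $L_1\boxtimes L_2$. The group $H^i(\A_1,L_1)$ vanishes unless $i\le1$ and $L_1$ has parity zero. Write $\zeta=\zeta^{[0]}+\zeta^{[1]}$ for the decomposition of a class by its K\"unneth degree on $\A_1$. Lemma~\ref{lem:parity} shows that
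\begin{equation}\label{e:nokunneth}
\zeta^{[1]}=0\quad\text{for }\zeta\in H^i(\A_1\times\C_2,L),\ i\le3,\ L\text{ of parity }i.
\end{equation}
In particular $(\eta^*\gamma\cup\eta^*\gamma')^{[1]}=0$ for the products in Definition~\ref{def:negligible}. Hence
\begin{equation}\label{e:alphabeta}
(\eta^*\Tor^*\alpha)^{[1]}=(\eta^*\eta_*\beta)^{[1]}
\end{equation}
for some $\beta\in H^2(\A_1\times\C_2,\OO^{m,m})$. Also $\beta^{[1]}=0$ by \eqref{e:nokunneth}.

Let $T:=\A_1\times\M_{1,2}^{\ct}\times\A_1$ parametrize chains $E_1\cup E_2\cup E_3$. The map $\varpi:T\to\A_1^3$ is the universal elliptic curve of the middle factor. There are two gluing maps $\nu,\nu':T\to\A_1\times\C_2$, given by
\[\nu=(E_1,\ E_2\cup E_3),\qquad\nu'=(E_3,\ E_2\cup E_1).\]
The fiber product of $\eta$ with itself is the disjoint union of the diagonal and $T$. Writing $\mathcal N$ for normal bundles,
\[\eta^*\eta_*\beta=c_1(\mathcal N_\eta)\cup\beta+\nu_*\nu'^*\beta.\]
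The first term has no component of degree one on $\A_1$, by \eqref{e:nokunneth}. So \eqref{e:alphabeta} equals $\nu_*\zeta$, where $\zeta$ is the component of $\nu'^*\beta$ of degree one on the first factor of $T$.

\smallskip
\textbf{Claim:} $\zeta=0$.
\smallskip

Since $\beta^{[1]}=0$, the class $\zeta$ has degree zero on the third factor. It thus has degree one on the middle factor. Its coefficients on the two outer factors have parity zero, so the same holds on the middle one. For such coefficients, $H^1(\M_{1,2}^{\ct},-)=H^1(\A_1,-)$. Therefore $\zeta=\varpi^*\zeta_0$ for a class $\zeta_0$ on $\A_1^3$ of K\"unneth type $(1,1,0)$.

Apply $\varpi_*\nu^*$ to \eqref{e:alphabeta}. The restriction of the left side to $T$ is pulled back by $\varpi$, so the left side gives zero. For the right side, the fiber product of $\nu$ with itself is the disjoint union of the diagonal and a copy of $\A_1^3$. This copy is the section of $\varpi$ on which the two markings of $E_2$ have collided. Its two maps to $T$ differ by the transposition $(23)$ of $E_2$ and $E_3$. On the diagonal, $\mathcal N_\nu$ has degree $-1$ along the fibers of $\varpi$, the self-intersection of a component of $E_2\cup E_3$. Consequently
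\[0=\varpi_*\nu^*\nu_*\zeta=-\zeta_0+(23)^*\zeta_0.\]
The two terms have K\"unneth types $(1,1,0)$ and $(1,0,1)$. So both vanish, which proves the claim.

Thus \eqref{e:alphabeta} is zero. Pullback from $\A_1\times\A_2$ to $\A_1\times\C_2$ is injective, because the relative canonical class has nonzero degree on fibers. We conclude that $(\alpha|_{\A_1\times\A_2})^{[1]}=0$, and so $\varrho(\alpha)=0$.
\end{proof}

\section{The Converse to Modularity}\label{s:4}

Label the markings of $\Mb_{3,2m}$ by $p_1,p_1',\dots,p_m,p_m'$, and let
\[\xi:\Mb_{3,2m}\to\Mb_g\]
glue each $p_i$ to $p_i'$. We turn classes on $\Mb_{3,2m}$ into classes on $B$ by integrating over the markings.

\begin{construction}
The universal abelian variety $\mathcal X\to\A_3$ carries a canonical pure class $\upsilon\in H^1(\mathcal X,V)$. It vanishes on the zero section and restricts to the identity of $V$ on each fiber. Its pullback by a sum of sections is the sum of the pullbacks.

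Let $\pi:\C\to B$ be the universal curve, with relative canonical class $K$. The Abel--Jacobi map $p\mapsto4p-K$ extends to $\C\to\mathcal X$. Let $u\in H^1(\C,V)$ be one quarter of the pullback of $\upsilon$, and put
\[u_x:=\ip{u,x}\in H^1(\C,\OO^{1,0}),\qquad u_y:=\ip{u,y}\in H^1(\C,\OO^{0,1}).\]
These classes are even. Each marking $p$ defines a map $\M_{3,2m}^{\ct}\to\C$, and we write $u(p)$ for the pullback of $u$. Over $\M_3$, the difference $u(p_i)-u(p_i')$ is the pullback of $\upsilon$ by the section $p_i-p_i'$. Define
\[\Psi:=\prod_{i=1}^m\big(u_x(p_i)-u_x(p_i')\big)\big(u_y(p_i)-u_y(p_i')\big)\quad\in H^{2m}(\M_{3,2m}^{\ct},\OO^{m,m}).\]
The forgetful map $\rho:\M_{3,2m}^{\ct}\to B$ is proper of relative dimension $2m$, and $2g-2=2m+4$. We obtain
\[\Phi:H^{2g-2}(\Mb_{3,2m})\to H^4(B,\OO^{m,m}),\qquad\Phi(\zeta):=\rho_*(\zeta\cup\Psi).\]
Its values are pure.
\end{construction}

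\begin{lemma}\label{lem:boundary}
If $\zeta$ is pushed forward along the gluing map of a boundary divisor of $\Mb_{3,2m}$, or is a multiple of a $\psi$ class, then $\Phi(\zeta)$ is negligible.
\end{lemma}

\begin{proof}
A boundary divisor either misses $\rho^{-1}(\M_3)$ or parametrizes curves with a rational tail. In the first case $\Phi(\zeta)$ vanishes on $\M_3$ and we are done. The class $\psi_p$ differs from $K(p)$ by boundary divisors. So it remains to treat rational tails and multiples of $K(p)$.

Expand $\Psi$ into monomials. Each has $2m$ factors $u_x$ or $u_y$, distributed among the $2m$ markings. On a divisor of rational tails, two of the $2m$ maps to $\C$ coincide, so two factors of each monomial are pulled back by the same map. For a multiple of $K(p)$, either some marking carries two factors or $p$ carries one. Note that $u_x^2=u_y^2=0$. Thus $\Phi(\zeta)$ is a sum of classes
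\begin{equation}\label{e:term}
(\pi f)_*(f^*\gamma\cup\zeta'),\qquad\gamma\in\{u_xu_y,\ Ku_x,\ Ku_y\},
\end{equation}
where $f$ is a proper map from a smooth stack to $\C$ and $\zeta'$ is even.

Let $\gamma\in H^i(\C,L)$ be one of these three classes, so that $i$ is $2$ or $3$.

\smallskip
\textbf{Claim:} There are even classes $\gamma_0\in H^i(B,L)$, $\gamma_1\in H^{i-1}(B,V\otimes L)$ and $\gamma_2\in H^{i-2}(B,L)$ such that, over $\M_3$,
\[\gamma=\gamma_0+\ip{u,\gamma_1}+K\gamma_2.\]

The right side defines a map from triples to $H^i(\C,L)$. The operations $\pi_*(K\cup-)$, $\pi_*(u\cup-)$ and $\pi_*$ define a map back. The composite on triples is triangular with diagonal entries $4,\pm1,4$, so it is invertible. Its entries are cup products with pure classes, so its inverse preserves purity. Choose the triple for which both sides have the same image under the map back. Over $\M_3$, the first map is bijective by the Leray--Hirsch theorem, and hence so is the second. This proves the claim.

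If $\gamma=u_xu_y$, then $4\gamma_2=\pi_*\gamma=\pm\ip{x,y}=0$. So in all three cases the nonzero $\gamma_j$ have degree $1$, $2$ or $3$. By the projection formula, \eqref{e:term} agrees on $\M_3$ with a sum of cup products of the first kind in Definition~\ref{def:negligible}. The difference is pure and vanishes on $\M_3$, so it is negligible too.
\end{proof}

\begin{lemma}\label{lem:hurwitz}
Let $d\ge2$ and let $\overline\HH_{g,d}\subseteq\Mb_g$ be the closure of $\HH_{g,d}$. Modulo negligible classes,
\[\Phi\big(\xi^*[\overline\HH_{g,d}]\big)\equiv\sum_{e\mid d}\lambda_{d,e}\,\Tor^*\alpha_e^{\prim},\qquad\lambda_{d,d}\ne0.\]
\end{lemma}

\begin{proof}
The class $\xi^*[\overline\HH_{g,d}]$ is represented by a cycle of dimension $m+4$ supported on $S:=\xi^{-1}(\overline\HH_{g,d})$. Every component of $S$ of this dimension occurs with positive coefficient \cite[Proposition 7.1]{Ful98}. By Lemma~\ref{lem:boundary}, we may ignore the terms of the cycle that lie in the boundary of $\Mb_{3,2m}$.

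Let $(C,p_i,p_i')$ be a point of $S\cap\M_{3,2m}$, with glued curve $X$. Then $X$ is the special fiber of a stable curve over a discrete valuation ring whose generic fiber has a degree $d$ map to an elliptic curve. After base change, the elliptic curve has good or multiplicative reduction.

If the reduction is good, the map extends over $X$. Indeed it extends over a regular model, and it contracts the exceptional rational curves. We obtain:
\begin{enumerate}
\item[(a)] There is a degree $d$ map $f:C\to E$ to an elliptic curve with $f(p_i)=f(p_i')$ for all $i$.
\end{enumerate}
If the reduction is multiplicative, pullback and norm extend to the semiabelian models \cite[I.2.7]{FC90}. They give homomorphisms $\mathbb G_m\to\mathrm{Pic}^0(X)\to\mathbb G_m$ whose composite is the $d$-th power. So a nontrivial character of the torus $\mathbb G_m^m\subseteq\mathrm{Pic}^0(X)$ extends to the whole group. The extension class of $\mathrm{Pic}^0(X)$ is $(p_i-p_i')_i$, so this means:
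\begin{enumerate}
\item[(b)] There is a nonzero $(n_i)\in\ZZ^m$ with $\sum n_i(p_i-p_i')=0$ in $J(C)$.
\end{enumerate}
These are countably many closed conditions. So each irreducible subvariety of $S\cap\M_{3,2m}$ satisfies one of them identically. Let $Y\subseteq S$ be irreducible and closed of dimension $m+4$, and not contained in the boundary.

\textbf{Case (b):} Over $\M_3$, the $m$ degree one classes $u_x(p_i)-u_x(p_i')$ are linearly dependent on $Y$. Their product vanishes there, and so does $\Psi$. Thus $\Phi[Y]$ is zero on $\M_3$, hence negligible.

\textbf{Case (a):} The locus (a) lies over the union of the fourfolds $\HH_{3,e}$ with $e\mid d$ and $e>1$, and its fibers have dimension $m$. So $Y$ dominates one of these fourfolds. Let $C\in\HH_{3,e}$ be very general, with elliptic subcurve $h:F\to J(C)$. The complementary abelian surface $A'\subseteq J(C)$ has Picard number one. Up to birational equivalence, the fiber of $Y$ over $C$ is a union of products $\Gamma_1\times\dots\times\Gamma_m$. Here each $\Gamma_i$ is a component of some $C\times_EC$ other than the diagonal.

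The difference map sends $\Gamma_i$ onto a curve in a translate of $A'$. The class of that curve is a positive multiple of the polarization of $A'$. Decompose $x=x_F+x_{A'}$, and likewise $y$. Up to a universal sign, the integral over $\Gamma_i$ of the $i$-th factor of $\Psi$ is a positive multiple of
\[-\ip{x_{A'},y_{A'}}=\ip{x_F,y_F}=\tfrac1e\ip{h^\dagger x,h^\dagger y}.\]
So the integral of $\Psi$ over the fiber of $Y$ is $\lambda_Y\ip{h^\dagger x,h^\dagger y}^m$, where $\lambda_Y\ne0$ and the sign of $\lambda_Y$ does not depend on $Y$.

On $\M_3$, both $\Phi[Y]$ and $\Tor^*\alpha_e^{\prim}$ come from the top Borel--Moore homology of $\HH_{3,e}$ with coefficients in $\OO^{m,m}$. An element of that group is determined by a flat section over a dense open subset. For $\Phi[Y]$ this section is the fiber integral. For $\Tor^*\alpha_e^{\prim}$ it is a positive multiple of $\ip{h^\dagger x,h^\dagger y}^m$. Modulo negligible classes, $\Phi[Y]$ is therefore a positive multiple of $\lambda_Y\Tor^*\alpha_e^{\prim}$.

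As the fiber integral is nonzero, $Y$ does not satisfy (b). A component of $S$ containing $Y$ must then satisfy (a), so it equals $Y$. Thus every $Y$ in Case (a) occurs in our cycle with positive coefficient, and there is no cancellation among them.

It remains to find such a $Y$ with $e=d$. Take a general primitive cover $f:C\to E$ of genus three and degree $d$, and general pairs $p_i\ne p_i'$ with $f(p_i)=f(p_i')$. Attach a rational tail to $E$ at each $f(p_i)$. Over it put a rational double cover joining $p_i$ to $p_i'$, and a copy of the tail at each of the other $d-2$ points of the fiber. The result is an admissible cover whose source stabilizes to $X$. Admissible covers can be smoothed \cite{HM82,ACV03}, and the smoothing is primitive because $f$ is. These points of $S$ form the required family of dimension $m+4$.
\end{proof}

The remaining input is the modularity theorem \cite{GGI26,Yao26}. It says that for every $g\ge2$, the series
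\begin{equation}\label{e:modular}
\frac{(-1)^g}{24}\lambda_{g-1}+\sum_{d\ge1}[\NL_{g,d}]\,q^d
\end{equation}
lies in $H^{2g-2}(\A_g)\otimes M_{2g}$, where $\lambda_{g-1}$ is a Chern class of the Hodge bundle.

\begin{theorem}[``The converse to modularity'']\label{thm:main}
Let $g\ge2$. A finite sum $\sum c_dZ_{g,d}$ vanishes in $H^{2g-2}(\M_g)$ if and only if $\sum c_da_d$ vanishes on $\Delta^2M_{2g-24}$.
\end{theorem}

\begin{proof}
On $\M_g$ we have $\lambda_{g-1}=0$ \cite{Loo95} and $Z_{g,1}=0$. So \eqref{e:modular} pulls back to an element of $H^{2g-2}(\M_g)\otimes\Delta^2M_{2g-24}$. In other words, there is a linear map
\begin{equation}\label{e:lift}
(\Delta^2M_{2g-24})^\vee\to H^{2g-2}(\M_g),\qquad a_d\mapsto Z_{g,d}.
\end{equation}
We must show that it is injective. Its source has basis $a_2,\dots,a_s$. By \eqref{e:triangular}, it suffices to show that $[\HH_{g,2}],\dots,[\HH_{g,s}]$ are linearly independent. This will also prove Corollary~\ref{cor:basis}.

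If $g\le11$ or $g=13$, then $s\le1$ and there is nothing to prove. If $g=12$, then $s=2$, and $[\HH_{12,2}]\ne0$ in cohomology by \cite{vZ18} and \cite[Theorem B]{ACC+24}. Assume $g\ge14$, and suppose that
\[\sum_{d=2}^tc_d[\HH_{g,d}]=0,\qquad c_t\ne0,\quad 2\le t\le s.\]

By \eqref{e:pure}, the class $\zeta:=\sum c_d[\overline\HH_{g,d}]$ is a sum of pushforwards along the gluing maps of the boundary divisors of $\Mb_g$. Consider the fiber product of such a gluing map with $\xi$. Each of its components either maps to $\Mb_{3,2m}$ as the gluing map of a boundary divisor, or is $\Mb_{3,2m}$ itself with excess class $-\psi_{p_i}-\psi_{p_i'}$ \cite[Appendix A]{GP03}. So $\Phi(\xi^*\zeta)$ is negligible by Lemma~\ref{lem:boundary}.

By Lemma~\ref{lem:hurwitz} and Remark~\ref{rmk:primitive}, there is then a class
\[\alpha=\sum_{d=1}^tc'_d\alpha_d,\qquad c'_t\ne0,\]
whose pullback to $B$ is negligible. Proposition~\ref{prop:negligible} gives $\varrho(\alpha)=0$. Since $\tau(1)=1$, Lemma~\ref{lem:restriction} turns this into
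\[\sum_{n=1}^{t-1}c''_nN_n=0,\qquad c''_{t-1}=c'_t\ne0.\]
By Theorem~\ref{thm:genustwo}, the functionals $a_1,\dots,a_{t-1}$ are linearly dependent on $S_{2g-12}$. But this space has dimension $s-1$, and $a_1,\dots,a_{s-1}$ is a basis of its dual. This contradicts $t\le s$.
\end{proof}

\section{Examples and a Numerical Check}\label{s:5}

In genus $14$ and $15$, the space $\Delta^2M_{2g-24}$ is spanned by
\[\Delta^2E_4=q^2+192q^3+\cdots\qquad\text{and}\qquad\Delta^2E_6=q^2-552q^3+\cdots\]
respectively. Therefore
\[Z_{14,3}=192\,Z_{14,2}\ne0,\qquad Z_{15,3}=-552\,Z_{15,2}\ne0.\]
The bielliptic and trielliptic classes are linearly independent exactly when $g=18$ or $g\ge20$.

\begin{remark}
The proof of Theorem~\ref{thm:genustwo} uses neither the value of $\kappa$ nor the modularity of $G-\kappa D^{b+1}\Delta$. One expects this series to be modular, and that gives a check on Section~\ref{s:2}. Take $b=1$. Averaging over the second $\SL_2$ gives $\Pi(j,i)=j-6i$. With $E_2=-24G_2$, Ramanujan's identities give
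\[G=-\tfrac1{48}\Delta(E_2^2+E_4),\qquad D^2\Delta=\tfrac1{12}\Delta(13E_2^2-E_4).\]
So $G+\frac1{52}D^2\Delta=-\frac7{312}\Delta E_4$ is the only modular correction of $G$ by a multiple of $D^2\Delta$. This agrees with the proof of Lemma~\ref{lem:cusp}, which gives
\[|\kappa|=\frac1{2(b+1)(b+12)}=\frac1{52}.\]
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} shows that every relation among the $d$-elliptic cycles in the Chow ring of $\M_g$ is one of the modular relations. We do not address whether all modular relations hold there. The theorem also produces no non-tautological class in genus $10$, $11$ or $13$, where the source of \eqref{e:lift} is zero.
\end{remark}

\begin{thebibliography}{ACC{\etalchar{+}}24}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ACC$^+$24]{ACC+24}
Veronica Arena, Samir Canning, Emily Clader, Richard Haburcak, Amy~Q. Li, Siao~Chi Mok, and Carolina Tamborini.
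\newblock Holomorphic forms and non-tautological cycles on moduli spaces of curves.
\newblock arXiv:2402.03874, 2024.

\bibitem[ACV03]{ACV03}
Dan Abramovich, Alessio Corti, and Angelo Vistoli.
\newblock Twisted bundles and admissible covers.
\newblock {\em Comm. Algebra}, 31(8):3547--3618, 2003.

\bibitem[Del74]{Del74}
Pierre Deligne.
\newblock Th\'eorie de Hodge, III.
\newblock {\em Publ. Math. IH\'ES}, 44:5--77, 1974.

\bibitem[FC90]{FC90}
Gerd Faltings and Ching-Li Chai.
\newblock {\em Degeneration of Abelian Varieties}.
\newblock Springer, 1990.

\bibitem[FM06]{FM06}
Jens Funke and John Millson.
\newblock Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms.
\newblock {\em Amer. J. Math.}, 128(4):899--948, 2006.

\bibitem[Ful98]{Ful98}
William Fulton.
\newblock {\em Intersection Theory}.
\newblock Springer, second edition, 1998.

\bibitem[GGI26]{GGI26}
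Luis Garc\'ia, Fran\c{c}ois Greer, and Aitor Iribar~L\'opez.
\newblock Symplectic Noether--Lefschetz modularity.
\newblock arXiv:2611.37860, 2026.

\bibitem[GK87]{GK87}
David Gabai and William~H. Kazez.
\newblock The classification of maps of surfaces.
\newblock {\em Invent. Math.}, 90:219--242, 1987.

\bibitem[GL24]{GL24}
Fran\c{c}ois Greer and Carl Lian.
\newblock Modularity of $d$-elliptic loci with level structure.
\newblock With an appendix by Naomi Sweeting. arXiv:2411.00957, 2024.

\bibitem[GP03]{GP03}
Tom Graber and Rahul Pandharipande.
\newblock Constructions of nontautological classes on moduli spaces of curves.
\newblock {\em Michigan Math. J.}, 51(1):93--109, 2003.

\bibitem[HM82]{HM82}
Joe Harris and David Mumford.
\newblock On the Kodaira dimension of the moduli space of curves.
\newblock {\em Invent. Math.}, 67:23--86, 1982.

\bibitem[HZ76]{HZ76}
Friedrich Hirzebruch and Don Zagier.
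\newblock Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus.
\newblock {\em Invent. Math.}, 36:57--113, 1976.

\bibitem[Lar26]{Lar26}
Hannah Larson.
\newblock Chow rings, cohomology rings, and point counts of moduli spaces of curves.
\newblock arXiv:2606.29656, 2026.

\bibitem[Lia21]{Lia21}
Carl Lian.
\newblock Non-tautological Hurwitz cycles.
\newblock arXiv:2101.11050, 2021.

\bibitem[Loo95]{Loo95}
Eduard Looijenga.
\newblock On the tautological ring of $\M_g$.
\newblock {\em Invent. Math.}, 121:411--419, 1995.

\bibitem[Nom54]{Nom54}
Katsumi Nomizu.
\newblock On the cohomology of compact homogeneous spaces of nilpotent Lie groups.
\newblock {\em Ann. of Math.}, 59:531--538, 1954.

\bibitem[Pet15]{Pet15}
Dan Petersen.
\newblock Cohomology of local systems on the moduli of principally polarized abelian surfaces.
\newblock {\em Pacific J. Math.}, 275(1):39--61, 2015.

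\bibitem[PT14]{PT14}
Dan Petersen and Orsola Tommasi.
\newblock The Gorenstein conjecture fails for the tautological ring of $\Mb_{2,n}$.
\newblock {\em Invent. Math.}, 196:139--161, 2014.

\bibitem[PT24]{PT24}
Dan Petersen and Orsola Tommasi.
\newblock Multiplicative Chow--K\"unneth decomposition and homology splitting of configuration spaces.
\newblock arXiv:2401.06455, 2024.

\bibitem[Sai90]{Sai90}
Morihiko Saito.
\newblock Mixed Hodge modules.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 26:221--333, 1990.

\bibitem[Sha81]{Sha81}
Freydoon Shahidi.
\newblock On certain $L$-functions.
\newblock {\em Amer. J. Math.}, 103(2):297--355, 1981.

\bibitem[Shi76]{Shi76}
Goro Shimura.
\newblock The special values of the zeta functions associated with cusp forms.
\newblock {\em Comm. Pure Appl. Math.}, 29:783--804, 1976.

\bibitem[vE58]{vE58}
Willem~T. van Est.
\newblock A generalization of the Cartan--Leray spectral sequence, I, II.
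\newblock {\em Indag. Math.}, 20:399--413, 1958.

\bibitem[vZ18]{vZ18}
Jason van Zelm.
\newblock Nontautological bielliptic cycles.
\newblock {\em Pacific J. Math.}, 294(2):495--504, 2018.

\bibitem[Yao26]{Yao26}
Hanyu Yao.
\newblock Cohomological modularity of Noether--Lefschetz cycles on $\A_g(N)$.
\newblock arXiv:2611.37619, 2026.

\bibitem[Zag08]{Zag08}
Don Zagier.
\newblock Elliptic modular forms and their applications.
\newblock In {\em The 1-2-3 of Modular Forms}, pages 1--103. Springer, 2008.

\end{thebibliography}

\end{document}
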